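\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{defi}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\renewcommand{\div}{{\rm div}\,}

\begin{document}
\title[Vortex formation in the linear wave regime]
{On the formation of vortices in the linear wave regime of the Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that long sound waves of small amplitude can create vortices in the Gross-Pitaevskii equation. In dimension two, we exhibit perturbations of a constant state, of wave-length $\eps^{-1}$ and amplitude $\eps^2$, which belong to the linear wave regime of B\'ethuel, Danchin and Smets, and for which the solution vanishes within a time of order $\eps^{-3}|\log\eps|^3$. For radial data this time is optimal up to logarithms. The result follows from an explicit criterion for converging pulses, valid in dimensions two and three. The proof follows an eigenvalue of a Zakharov-Shabat operator across its spectral gap. It justifies the law of motion of ring dark solitons, uniformly up to the speed of sound.
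\end{abstract}

\maketitle

\section{Introduction}

The Gross-Pitaevskii equation
$$
i\partial_\tau\Psi+\Delta\Psi=\Psi(|\Psi|^2-1),\qquad (X,\tau)\in\R^N\times\R,
\leqno{(GP)}
$$
with $\Psi\to1$ at infinity, carries two basic kinds of excitations: sound waves, and vortices, which are located at the zeros of $\Psi$. This paper shows that the former can turn into the latter, however long and weak they are initially.

As long as $\Psi=\rho e^{i\varphi}$ has no zeros, waves of length $\eps^{-1}$ are described by the functions $(a_\eps,u_\eps)$ defined by
\begin{equation}\label{scale}
\rho^2=1+\frac{\eps}{\sqrt2}\,a_\eps(\eps X,\eps\tau),\qquad 2\nabla\varphi=\eps\,u_\eps(\eps X,\eps\tau).
\end{equation}
We set
$$
M=\|(a^0_\eps,u^0_\eps)\|_{H^{s+1}\times H^s},
$$
and denote by $\mathcal T\in(0,+\infty]$ the first positive time at which $\Psi$ vanishes. The \emph{linear wave regime} of B\'ethuel, Danchin and Smets \cite{BDS} is the one in which $\eps M$ is small. They proved that $(a_\eps,u_\eps)$ is then close to a linear wave for a long time, and that, for $s>2+\frac N2$ and $\eps\le1$,
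\begin{equation}\label{BDS}
\mathcal T\geq c\,\eps^{-2}M^{-1}\quad\text{for all }N,\qquad \mathcal T\geq c\,\eps^{-7/3}M^{-4/3}\quad\text{if }N=2,
\end{equation}
with further improvements for $N\geq3$. These bounds leave open whether a vortex ever appears. Our first main result shows that it may.

\begin{thm}\label{thm:un}
Let $N=2$ and $s>3$. There exists $C=C(s)$ such that, for every small $\eps>0$, there is an open set $\mathcal O_\eps\subset 1+H^{s+1}(\R^2)$ of non-vanishing initial data, containing smooth radial ones, on which
$$
M\leq C|\log\eps|^{3/2}\qquad\text{and}\qquad \mathcal T\leq C\eps^{-3}|\log\eps|^3.
$$
Moreover, for each $\ell\geq1$ and all data in a non-empty open subset of $\mathcal O_\eps$, the solution has, at some time $\tau\leq C\eps^{-3}|\log\eps|^3$, at least $\ell$ non-degenerate zeros of degree $+1$ and $\ell$ of degree $-1$.
\end{thm}

\begin{rem}
i) The data of Theorem \ref{thm:un} lie deep inside the linear wave regime, since $\eps M\to0$. For $0<\sigma\le s$, the $\dot H^\sigma$ norm of $(\rho^2-1,\nabla\varphi)$ is initially $O(\eps^\sigma|\log\eps|^{3/2})$.

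ii) The zeros are not due to linear focusing. The linearized flow is bounded in Sobolev spaces, so that it would keep $|\rho^2-1|\leq C\eps M$ for all time.

iii) There is no analogue for $N=1$. The energy is then $O(\eps M^2)$, whereas a zero costs a fixed amount of energy.
\end{rem}

Theorem \ref{thm:un} is derived from a criterion for radial pulses. Given real functions $A,U\in\mathcal C^\infty_c(\R)$ and a radius $R$, consider the datum
\begin{equation}\label{pulse}
\Psi^0(X)=\sqrt{1+\eps^2A(y)}\,\exp\Bigl(-i\eps\int_y^\infty U\Bigr),\qquad y=\frac{\eps(|X|-R)}{\sqrt2}.
\end{equation}

\begin{thm}\label{thm:deux}
Let $N\in\{2,3\}$. Assume that the operator $-\partial_y^2+A-U$ on $L^2(\R)$ has a negative lowest eigenvalue $-k^2$, with $k>0$, and that
\begin{equation}\label{crit}
\int_\R(A^2+U^2)<\frac{16}{3}k^3.
\end{equation}
For every $\delta\in(0,1)$ there exist $\eps_0>0$ and $C>0$ with the following property. If $0<\eps\leq\eps_0$ and
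$$
R\geq C\eps^{-3}|\log\eps|^3\quad(N=2),\qquad R\geq C\eps^{-3}\quad(N=3),
$$
then the solution with datum \eqref{pulse} vanishes on a sphere $|X|=R_*$ at a time $\tau_*$, where
$$
\Bigl|\frac{\sqrt2\,\tau_*}{R}-1\Bigr|\leq\delta,\qquad \Bigl|\frac{R_*}{(k\eps)^{3/(N-1)}R}-1\Bigr|\leq\delta.
$$
At that time, more than half of the energy lies in the shell $\bigl||X|-R_*\bigr|\leq C$. Every solution, radial or not, whose datum is close enough to $\Psi^0$ in $H^2$ also vanishes at a positive time $\tau\leq(1+\delta)R/\sqrt2$.
\end{thm}

\begin{rem}
i) Condition \eqref{crit} says that the deepest incoming soliton contained in the pulse accounts for more than half of its energy. The pulse need not be close to a soliton. For instance, if $A=-U=-\frac12 k(k+1)\cosh^{-2}y$, then \eqref{crit} holds for $|k-3|<2\sqrt2$, and it persists for compactly supported approximations.

ii) For $N=3$ and $R=C\eps^{-3}$, the quantity $\eps M$ is bounded, but it is not small.
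\end{rem}

For radial data, the power of $\eps$ in Theorem \ref{thm:un} cannot be improved.

\begin{thm}\label{thm:trois}
Let $N=2$ and $s\geq6$. There exists $c=c(s)>0$ such that, for $0<\eps\leq1$ and every non-vanishing radial datum in $1+H^{s+1}$ with $0<\eps M\leq c$,
$$
\mathcal T\geq\frac{c}{\eps^3M^2|\log(\eps M)|}.
$$
\end{thm}

Thus the earliest time at which a radial datum with $M\leq C|\log\eps|^{3/2}$ produces a zero lies between $c\eps^{-3}|\log\eps|^{-4}$ and $C\eps^{-3}|\log\eps|^3$. We do not decide whether vortices can form with $M$ bounded, whether non-radial data can produce them much earlier, or how long they survive.

\medskip

Solutions of $(GP)$ which develop zeros were already known outside the long-wave regime. Audiard \cite{Au} obtained one by starting from a function with a zero and reversing time. Enciso and Peralta-Salas \cite{EP} realized arbitrary reconnection patterns in $\R^3$, working at small scales where the equation is essentially linear. In the opposite direction, small localized perturbations disperse in dimension three \cite{GNT,AH}. For nearly planar long waves, the dynamics on the time scale $\eps^{-3}$ is governed by the KdV and KP-I equations \cite{BGSS,CR}. Approximations of this kind concern solutions whose amplitude remains of order $\eps^2$, whereas we have to follow its growth up to order one.

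The mechanism behind Theorem \ref{thm:deux} is familiar in physics. Kivshar and Yang \cite{KY} found by formal perturbation theory that a converging ring dark soliton deepens until it becomes black, and then expands. See also \cite{KK}, and \cite{Th} for numerical evidence of its break-up into vortices. We are not aware of an earlier proof of their law of motion. The small-amplitude stage is formally described by the cylindrical KdV equation, for which the difficulties raised by solitary waves are discussed in \cite{HPS}.

\medskip

Let us describe the proof. For a radial solution, write $\Psi(X,\tau)=\psi(x,t)$ with $x=|X|/\sqrt2$ and $t=\tau/2$, and let $d=N-1$. Then
\begin{equation}\label{rad}
i\psi_t+\psi_{xx}+\frac dx\psi_x=2(|\psi|^2-1)\psi,
\end{equation}
and the conserved energy is a constant multiple of
$$
\cE=\int_0^\infty e(\psi)\,x^d\,dx,\qquad e(\psi)=|\psi_x|^2+(|\psi|^2-1)^2.
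$$
For $d=0$ the equation is integrable \cite{ZS}. Its dark solitons correspond to the eigenvalues $z\in(-1,1)$ of the self-adjoint operator
$$
\mathcal L_\psi=\begin{pmatrix}i\partial_x&-i\psi\\ i\bar\psi&-i\partial_x\end{pmatrix}.
$$
They have speed $-2z$, width $\kappa^{-1}$ and energy $\frac83\kappa^3$, where
$$
\kappa=\sqrt{1-z^2}.
$$
We follow one such eigenvalue under the flow \eqref{rad}, without comparing $\psi$ with a soliton. The angle $\theta$ of the eigenfunction solves
\begin{equation}\label{ric}
\theta_x=2w,\qquad\text{where}\quad \xi=p+iq:=\psi e^{-i\theta},\quad w:=q-z.
\end{equation}
The variables $(p,w)$ are controlled by the energy, thanks to the following identity.

\begin{prop}\label{prop:1}
Let $\psi$ be smooth, let $z\in(-1,1)$, and let $\theta$ be a real solution of \eqref{ric}. Then
\begin{equation}\label{bogo}
e(\psi)=\Pi_x+B^2+w_x^2+4w^2(1-w^2),
\end{equation}
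where
$$
\Pi=\tfrac23p^3-2p(\kappa^2-w^2),\qquad B=p_x+\kappa^2-p^2-3w^2-2zw.
$$
\end{prop}

Let $\av{\cdot}$ denote the average with respect to the density of the eigenfunction, and let $r=\av{x}$. To leading order,
$$
\dot z=-\frac{2d}r\av{p^2+w^2+zw},\qquad\dot r=-2z+2\av w.
$$
This system is not closed. However, three local conservation laws, tested against functions of the cumulated density of the eigenfunction, show that in time average $\av w$ and $\av{w^2}$ vanish and $\av{p^2}$ equals $\kappa^2/3$. The error is $O(\kappa^2(\kappa^3r)^{-1/3})$, uniformly as $\kappa\to0$. Hence $\kappa^3r^d$ is almost conserved, which is the law of \cite{KY}. No Gronwall argument is involved, so that the errors made at the $O(|\log\eps|)$ successive scales only add up. The eigenvalue therefore crosses $z=0$, and a degree argument turns this crossing into a zero of $\psi$.

Following a Lax eigenvalue under a perturbation is the basis of formal soliton perturbation theory \cite{KN}. The passage from $\psi$ to $(p,w)$ is a Miura transform, a tool used for soliton stability by Merle and Vega \cite{MV}. Our third conservation law was suggested by the use of the reciprocal of the diagonal Green function in \cite{KV}. Finally, Theorem \ref{thm:trois} combines the energy estimate of \cite{BDS} with a radial dispersive estimate in the spirit of \cite{KSS}.

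\section{Well-posedness and the Zakharov-Shabat operator}\label{s:prel}

For $N=2,3$, equation $(GP)$ is globally well-posed in $1+H^1$ \cite{BS}, and the condition $\Delta\Psi\in L^2$ is propagated \cite{Ge}. Together with the local theory in the algebras $H^\sigma$, this shows that $(GP)$ defines a continuous flow on $1+H^\sigma$ for every $\sigma\geq2$. A solution is called smooth if $\Psi^0-1\in H^\infty$.

We say that a smooth function $\psi:\R\to\C$ is \emph{admissible} if it is a constant of modulus one near $-\infty$ and if $\psi-1\in H^\infty(0,\infty)$. The essential spectrum of $\mathcal L_\psi$ is then $\R\setminus(-1,1)$. By a smooth family we mean one which depends smoothly on finitely many parameters in each $\mathcal C^k_b(\R)$, and is admissible locally uniformly.

\begin{lem}\label{l:spec}
Let $\psi$ be admissible. A number $z\in(-1,1)$ is an eigenvalue of $\mathcal L_\psi$ if and only if \eqref{ric} has a solution such that
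\begin{equation}\label{lim}
\xi(x)\to\mp\kappa+iz\quad\text{as }x\to\pm\infty.
\end{equation}
It is then simple, with eigenfunction $\phi=\sqrt{n/2}\,(e^{i\theta/2},e^{-i\theta/2})$, where
\begin{equation}\label{n}
n_x=2pn,\qquad\int_\R n=1.
\end{equation}
Along a smooth family, $z$, $\theta$, $n$ and $r=\int xn$ extend locally as smooth functions of the parameters. The derivatives of $\phi$ decay exponentially, and \eqref{lim} holds locally uniformly.
\end{lem}

\begin{proof}
The eigenvalue problem reads $\phi_1'=-iz\phi_1+\psi\phi_2$, $\phi_2'=iz\phi_2+\bar\psi\phi_1$. The Wronskian of two solutions is constant, so that eigenvalues are simple. By the symmetry $(\phi_1,\phi_2)\mapsto(\bar\phi_2,\bar\phi_1)$, we may take $\phi_2=\bar\phi_1$. This function never vanishes, and in polar coordinates the system becomes \eqref{ric} and \eqref{n}. If \eqref{lim} holds, then $n$ decays exponentially and $z$ is an eigenvalue.

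Conversely, near $+\infty$, equation \eqref{ric} is a small perturbation of $\theta_x=-2\sin\theta-2z$. This flow on the circle has a repelling equilibrium, where $\xi=-\kappa+iz$, and an attracting one, where $\xi=\kappa+iz$. Fix small neighbourhoods of the two. There is a locally uniform $x_1$ such that a solution which is outside the first at some $x\geq x_1$ eventually stays in the second. In that case $n$ grows exponentially. Hence the eigenfunction stays in the first neighbourhood on $[x_1,\infty)$. The argument at $-\infty$ is symmetric.

The other assertions follow from perturbation theory for a simple isolated eigenvalue. It applies in exponentially weighted spaces as well, since conjugation by $\exp(\sigma\sqrt{1+x^2})$ changes $\mathcal L_\psi$ by a bounded operator of norm at most $\sigma$.
\end{proof}

We write $\av f=\int_\R nf$ and $m(x)=\int_x^\infty n$. We shall often use the relation $\av{p_x}=-2\av{p^2}$, as well as the classical inequality
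\begin{equation}\label{Phi}
e(\psi)\geq|\partial_x\Phi(|\psi|)|,\qquad\Phi(s)=2s-\tfrac23s^3,\qquad\Phi(1)=\tfrac43.
\end{equation}

\section{Proof of Proposition \ref{prop:1}, and related results}

\subsection{Proof of the identity}

Set $\beta=p^2+w^2-\kappa^2$. Then $B+\beta=p_x-2qw$, and
\begin{equation}\label{psix}
\psi_xe^{-i\theta}=(p_x-2qw)+i(w_x+2pw),\qquad|\psi|^2-1=\beta+2zw.
\end{equation}
Since $\Pi_x=2\beta p_x+4pww_x$, we get
\begin{align*}
e(\psi)-B^2-w_x^2&=2\beta(p_x-2qw)-\beta^2+4pww_x+4p^2w^2+(\beta+2zw)^2\\
&=\Pi_x+4w^2(p^2+z^2-\beta),
\end{align*}
and $p^2+z^2-\beta=1-w^2$.\qed

\subsection{Dominant kinks}

We now fix $\gamma\in(0,\frac12)$. Until the end of Section \ref{ss:zero}, and in Appendix \ref{a:trunc}, the constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\gamma$. In particular they are independent of $\kappa$.

\begin{defi}
A \emph{kink} of an admissible function $\psi$ is a pair $(z,\theta)$ satisfying \eqref{ric}, \eqref{lim} and $\sup|w|<1$. It is \emph{dominant} if $\int_\R e(\psi)\leq\frac83(2-\gamma)\kappa^3$.
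\end{defi}

For a kink, the quantity $D=B^2+w_x^2+4w^2(1-w^2)$ is non-negative. Proposition \ref{prop:1} yields
\begin{equation}\label{sandwich}
-D\leq\Pi_x\leq e(\psi),\qquad\Pi(\pm\infty)=\pm\tfrac43\kappa^3,\qquad\int D=\int e(\psi)-\tfrac83\kappa^3.
\end{equation}

\begin{lem}\label{l:kink}
A dominant kink has the following properties.

i) We have $\sup w^2\leq1-\gamma^{2/3}$, $\sup|p|\lesssim\kappa$, and
$$
\|w\|_{H^1}+\|B\|_{L^2}\lesssim\kappa^{3/2},\qquad\|p+\kappa\|_{L^2(r,\infty)}+\|p-\kappa\|_{L^2(-\infty,r)}\lesssim\kappa^{1/2}.
$$

ii) We have $n(r)\asymp\kappa$ and, whenever $x$ lies between $r$ and $y$,
$$
e^{-3\kappa|y-x|}\lesssim n(y)/n(x)\lesssim e^{-\kappa|y-x|}.
$$
In particular, $m\asymp n/\kappa$ for $x\geq r$, and $1-m\asymp n/\kappa$ for $x\leq r$.

iii) For each $\Lambda\geq1$ there are points $x_\pm$, with $0<\pm(x_\pm-r)<\Lambda/\kappa$, such that
$$
|\xi(x_\pm)\pm\kappa-iz|\lesssim\kappa\Lambda^{-1/2},\qquad\int_{x_-}^{x_+}e(\psi)\geq\kappa^3\bigl(\tfrac83-O(\Lambda^{-1/2})\bigr).
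$$
\end{lem}

\begin{proof}
By \eqref{sandwich}, $\int D\leq\frac83(1-\gamma)\kappa^3$. Since $w$ vanishes at $\pm\infty$,
$$
\int D\geq4\int|ww_x|\sqrt{1-w^2}\geq\tfrac83\bigl(1-(1-\sup w^2)^{3/2}\bigr).
$$
This gives the bound on $\sup w^2$, and then those on $\|w\|_{H^1}$ and $\|B\|_{L^2}$. Next,
$$
\int p_x^2+(\kappa^2-p^2)^2=\tfrac83\kappa^3+\int(B+3w^2+2zw)^2\lesssim\kappa^3.
$$
Hence $\kappa^2p-p^3/3$ has total variation $O(\kappa^3)$, and $|p|\lesssim\kappa$.

For a small $\sigma>0$, let $Q_\pm=\{|p\pm\kappa|+|w|\leq\sigma\kappa\}$. On $Q_\pm$ we have $\Pi=\kappa^3(\pm\frac43+O(\sigma))$. By \eqref{sandwich}, $\Pi$ cannot decrease by more than $\frac83(1-\gamma)\kappa^3$. We may therefore fix $\sigma=\sigma(\gamma)$ so that $Q_-$ lies to the left of $x_0=\inf Q_+$. By the $L^2$ bounds on $w$ and $\kappa^2-p^2$, the complement of $Q_+\cup Q_-$ has measure $O(1/\kappa)$. On $Q_\pm$ we have $|p\pm\kappa|\lesssim|\kappa^2-p^2|/\kappa$. This proves the last bound in i), with $x_0$ in place of $r$.

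By \eqref{n} and the Cauchy-Schwarz inequality, if $x$ lies between $x_0$ and $y$, then
$$
\Bigl|\log\frac{n(y)}{n(x)}+2\kappa|y-x|\Bigr|\lesssim\sqrt{\kappa|y-x|}.
$$
This gives ii) with $x_0$ in place of $r$, whence $|r-x_0|\lesssim1/\kappa$. Since $|p|\lesssim\kappa$, we may then replace $x_0$ by $r$ in both statements. Finally, the points $x_\pm$ exist by i), and $\int_{x_-}^{x_+}e(\psi)\geq\Pi(x_+)-\Pi(x_-)$.
\end{proof}

\subsection{Truncation}\label{ss:trunc}

Let now $\psi$ be the profile of a smooth radial solution, with $d\in\{1,2\}$, and let $I_0>0$ satisfy
\begin{equation}\label{I0}
\cE\leq\tfrac{16}3(1-\gamma)I_0.
\end{equation}
We have no useful information on $\psi$ near the origin, so we cut that region off. Fix $\lambda=\lambda(\gamma)\in(0,\frac1{10})$ such that $2-2\gamma\leq(2-\gamma)(1-5\lambda)^4$. Fix also smooth functions $\chi_1,\chi_2:\R\to[0,1]$, equal to $0$ near $(-\infty,1-\lambda]$ and to $1$ near $[1,\infty)$, with $\chi_2=1$ on the support of $\chi_1$.

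Assume that $b\geq1$ and that $\psi=\rho e^{i\varphi}$ does not vanish on $Z_b=[(1-\lambda)b,b]$. We define an admissible function $\psi^b$ by $\psi^b=\psi$ on $[b,\infty)$ and $\psi^b=\rho^be^{i\varphi^b}$ on $(-\infty,b]$, where
$$
\rho^b=1+\chi_2(x/b)(\rho-1),\qquad\varphi^b_x=\chi_1(x/b)\varphi_x,\qquad\varphi^b(b)=\varphi(b).
$$
On $Z_b$ we have $|(\rho^b)^2-1|\leq|\rho^2-1|$, $\rho^b|\varphi^b_x|\leq\rho|\varphi_x|$ and $|\rho^b_x|\leq|\rho_x|+O(b^{-1})|\rho^2-1|$. Therefore
\begin{equation}\label{etr}
\int_\R e(\psi^b)\leq\bigl(1+O(b^{-1})\bigr)\int_{(1-\lambda)b}^\infty e(\psi).
\end{equation}

\begin{defi}
A \emph{track} on a time interval consists of a smooth function $b(t)$, such that $\psi(t)$ does not vanish on $Z_{b(t)}$, and a smooth family of kinks of $\psi(t)^{b(t)}$, which satisfy
\begin{equation}\label{track}
1-3\lambda\leq\frac br\leq1-\lambda,\quad|\dot b|\leq10,\quad I:=\kappa^3r^d\geq(1-\lambda)I_0,\quad K:=\kappa^3r\geq K_*.
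\end{equation}
Here $K_*$ is a large constant depending only on $\gamma$.
\end{defi}

\begin{lem}\label{l:track}
Along a track, the kink is dominant, and $\gamma/4\leq|\psi|\leq\sqrt3$ on $Z_b$.
\end{lem}

\begin{proof}
By \eqref{I0}, \eqref{track} and the choice of $\lambda$,
$$
\int_{(1-5\lambda)r}^\infty e(\psi)\leq\frac{\cE}{((1-5\lambda)r)^d}\leq(1-5\lambda)\,\tfrac83(2-\gamma)\kappa^3.
$$
Since $r\geq K_*$, dominance follows from \eqref{etr}. Apply Lemma \ref{l:kink} iii) with $\Lambda=\lambda\kappa r/2\geq\lambda K_*/2$. It shows that the energy of $\psi$ on $[(1-5\lambda)r,(1-\frac\lambda2)r]$ is at most $\frac83(1-\frac\gamma2)$. This interval extends by at least $\lambda r/2$ on each side of $Z_b$, so that each side contains a point where $|\psi|=1+O(r^{-1/2})$. By \eqref{Phi}, for $x\in Z_b$,
$$
2\bigl(\tfrac43-\Phi(|\psi(x)|)\bigr)\leq\tfrac83(1-\tfrac\gamma2)+O(r^{-1/2}).
$$
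Thus $\Phi(|\psi(x)|)\geq\gamma/2$, which gives the claim.
\end{proof}

\section{The law of motion}

In Sections \ref{ss:evol} and \ref{ss:aver} we consider a track, and all the notation refers to its kink. By \eqref{rad}, the function
$$
\cH=e^{-i\theta}\bigl(\partial_t-i\partial_x^2+2i(|\psi^b|^2-1)\bigr)\psi^b,\qquad b=b(t),
$$
is equal to $i\frac dx\psi_xe^{-i\theta}$ for $x>b$.

\subsection{Evolution of the eigenfunction}\label{ss:evol}

Define $v$, $\vartheta$ and $\mu$ by
\begin{equation}\label{def}
v=2(w-z),\qquad\theta_t=2B+\vartheta,\qquad n_t+(nv)_x=\mu n.
\end{equation}

\begin{lem}\label{l:evol}
We have
\begin{equation}\label{lin}
(n\vartheta)_x=2n(\Im\cH-\dot z),\qquad\mu_x=2\Re\cH+2q\vartheta,
\end{equation}
with $n\vartheta\to0$ at $\pm\infty$ and $\av\mu=0$.
\end{lem}

\begin{proof}
Insert $\psi^b=\xi e^{i\theta}$ in the definition of $\cH$. Since $\theta_x=2w$ and $\theta_t+4w^2+2(|\xi|^2-1)=2p_x+\vartheta$, we obtain
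$$
\xi_t=i\xi_{xx}-4w\xi_x-2w_x\xi-i(2p_x+\vartheta)\xi+\cH,
$$
that is,
$$
p_t=-(w_x+vp)_x+q\vartheta+\Re\cH,\qquad q_t=B_x-p\vartheta+\Im\cH.
$$
On the other hand, \eqref{def} gives $\mu_x=2p_t+2(w_x+vp)_x$ and
\begin{equation}\label{wt}
q_t-\dot z=w_t=B_x+\tfrac12\vartheta_x.
\end{equation}
Comparing these relations yields \eqref{lin}. The last two assertions follow from Lemma \ref{l:spec} and from $\int n=1$.
\end{proof}

At a fixed time, Lemma \ref{l:evol} determines $(\dot z,\vartheta,\mu)$ linearly from $\cH$; in particular $\dot z=\av{\Im\cH}$. We split $\cH=\cH^0+\cH^1$, with $\cH^0=\mathbf 1_{x>b}\cH$, and split $(\dot z,\vartheta,\mu)$ accordingly. The second part comes from a region where $n$ is exponentially small. The following bound is proved in Appendix \ref{a:trunc}.

\begin{lem}\label{l:trunc}
With $\varpi(x)=(1+|x-r|)\,e^{-\kappa\,{\rm dist}(x,[r,2r])}$, we have
$$
|\dot z^1|+\int_\R\varpi\,(|\vartheta^1|+|\mu^1|)\lesssim r^{-10}.
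$$
\end{lem}

As for the first part, $\|\cH^0\|_{L^2}\lesssim\kappa^{3/2}/r$. We integrate the first equation in \eqref{lin} from $+\infty$ if $x\geq r$, and from $-\infty$ otherwise. Lemma \ref{l:kink} ii) and the Cauchy-Schwarz inequality then give successively
\begin{equation}\label{pert}
|\dot z^0|\lesssim\frac{\kappa^2}r,\qquad|\vartheta^0|\lesssim\frac\kappa r,\qquad|\mu^0(x)-\mu^0(y)|\lesssim\frac{1+\kappa|x-y|}r.
\end{equation}
Set $\nu(x)=\int_x^\infty\mu n=-\int_{-\infty}^x\mu n$. Since $\av{\mu^0}=0$, we deduce that
\begin{equation}\label{nu}
|\mu^0|+\frac{\kappa|\nu^0|}n\lesssim\frac{1+\kappa|x-r|}r\ \text{ on }\R,\qquad|\nu^0-m\mu^0|\lesssim\frac mr\ \text{ on }[r,\infty).
\end{equation}

By \eqref{psix}, $\dot z^0=d\,\av{x^{-1}\mathbf 1_{x>b}(p_x-2qw)}$. Moreover $|x^{-1}\mathbf 1_{x>b}-r^{-1}|\lesssim|x-r|/r^2$ and $\av{|x-r||\psi^b_x|}\lesssim\kappa$. Using also $\dot r=\av v+\av{(x-r)\mu}$, we arrive at
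\begin{equation}\label{ode}
r\dot z=-2d\,\av{p^2+w^2+zw}+O(\kappa^2/K),\qquad\dot r=-2z+2\av w+O(\kappa^2/K).
\end{equation}
In particular,
\begin{equation}\label{slow}
|\dot r|\leq5,\qquad|\dot z|\lesssim\kappa^2/r,\qquad|\dot\kappa|\lesssim\kappa/r.
\end{equation}

\subsection{Time averages}\label{ss:aver}

We call \emph{step} a time interval $[t_0,t_0+h]$ of the track with $h\leq r(t_0)/10$. By \eqref{slow}, each of $r$, $\kappa$ and $K$ varies by a bounded factor during a step. For a function $f$ of time, we write $f\approx0$ if, on every step,
$$
f=\dot g+O(\kappa^2K^{-1/3})\quad\text{for some}\quad g=O(\kappa^2rK^{-1/3}).
$$
In that case, if $|c|+r|\dot c|\leq c_0$ on a step, integration by parts gives
\begin{equation}\label{ibp}
\Bigl|\int_{t_0}^{t_0+h}cf\,dt\Bigr|\lesssim c_0\,\kappa^2rK^{-1/3}.
\end{equation}
Note also that $f\approx0$ implies $zf\approx0$.

\begin{prop}\label{prop:aver}
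Along a track, $\av w\approx0$, $\av{w^2}\approx0$ and $3\av{p^2}-\kappa^2\approx0$. Consequently
\begin{equation}\label{law}
F_1:=r\dot z+\tfrac{2d}3\kappa^2\approx0,\qquad F_2:=\dot r+2z\approx0.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{def}, $m_t+vm_x=\nu$. Hence, if $f_t+(vf+j)_x=S$ and if $G=G(m)$ makes the boundary terms vanish, then
\begin{equation}\label{master}
\frac d{dt}\int Gf=\int G'\,(\nu f-nj)+\int GS.
\end{equation}

\noindent{\bf Step 1:} The weights.

Let $L=K(t_0)^{2/3}$, so that $L^{-1/2}\asymp L/K\asymp K^{-1/3}$. Let $\omega(m)=\chi(L^{-1}\log\frac1m)$, where $\chi$ is a fixed smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By Lemma \ref{l:kink} ii), the set $\mathcal F=\{e^{-2L}\leq m\leq e^{-L}\}$ is contained in $[r,r+3L/\kappa]\subset[r,2r]$.

We take $G=P\omega$, where $P$ is a polynomial. Let $l=1$, or let $l=2$ and $P(0)=0$. Then $G^{(l)}-P^{(l)}$ is supported in $\{m\leq e^{-L}\}\subset(r,\infty)$, where it is $O(1+\mathbf 1_{\mathcal F}/(Lm))$. Since $n\asymp\kappa m$ there,
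\begin{equation}\label{far}
\|(G^{(l)}-P^{(l)})\,n\|_{L^2}\lesssim(\kappa/L)^{1/2}.
\end{equation}
Similarly, $\int|G'|n\lesssim1$ and, by \eqref{nu},
\begin{equation}\label{Gnu}
\int|G'\nu^0|\lesssim\frac L{\kappa r}\asymp\kappa^2K^{-1/3}.
\end{equation}

In the three identities below, $\vartheta$ and $\mu$ are integrated against functions which are $O(\varpi/\kappa)$. This includes the terms containing $\nu$, by Fubini's theorem: the coefficient of $\nu$ is $O(1/\kappa)$ on $(-\infty,r]$, is $O(1/n)$ on $[r,2r]$, and vanishes elsewhere. By Lemma \ref{l:trunc}, the contribution of $\cH^1$ is thus $O(r^{-8})$. This is negligible because $\kappa^2K^{-1/3}\geq r^{-2/3}$, and we only estimate the contribution of $\cH^0$.

\smallskip\noindent{\bf Step 2:} The densities $1$ and $w$.

Take $P=1-m$, so that $\int|G|\lesssim L/\kappa\asymp\kappa^2rK^{-1/3}$. Apply \eqref{master} with $f=1$, $j=-2w$ and $S=0$. By \eqref{far}, \eqref{Gnu} and $\|w\|_{L^2}\lesssim\kappa^{3/2}$,
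$$
\frac d{dt}\int G=-2\av w+O(\kappa^2K^{-1/3}).
$$
Thus $\av w\approx0$.

By \eqref{wt}, we may also take $f=w$, $j=-(B+vw)-\vartheta/2$ and $S=0$. Since $\|B+vw\|_{L^2}\lesssim\kappa^{3/2}$, the same estimates and \eqref{pert} give
$$
\frac d{dt}\int Gw=-\av{B+vw}+O(\kappa^2K^{-1/3}).
$$
Now $B+vw=p_x+\kappa^2-p^2-w^2-4zw$, and therefore
\begin{equation}\label{id2}
3\av{p^2}+\av{w^2}-\kappa^2\approx0.
\end{equation}

\noindent{\bf Step 3:} The density $q/n$.

We have $B_x+vw_x+2qv_x=p_{xx}-2pp_x$. With \eqref{def} and \eqref{wt}, this gives
$$
\Bigl(\frac qn\Bigr)_t+\Bigl(\frac{vq-p_x}n\Bigr)_x=\frac{\frac12\vartheta_x+\dot z-q\mu}n.
$$
Take $P=m(1-m)^2$. Then $|G'|+\kappa|G|/n\lesssim(1-m)\mathbf 1_{m\geq e^{-2L}}$, and $\int|G|/n\lesssim L/\kappa^2$. After integrating $\vartheta_x$ by parts, \eqref{master} becomes
\begin{equation}\label{third}
\frac d{dt}\int\frac{Gq}n=\int G'p_x+\int\frac qn(G'\nu-G\mu)+\int\Bigl(\frac{G'}2+\frac{pG}n\Bigr)\vartheta+\dot z\int\frac Gn.
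\end{equation}
By \eqref{pert}, the last two terms are $O(L/r)$. In the second one we write
$$
G'\nu-G\mu=m\Bigl(\frac Gm\Bigr)'\nu+\frac Gm(\nu-m\mu).
$$
Here $|m(G/m)'|\lesssim m(1-m)+\mathbf 1_{\mathcal F}/L$ and $G/m=(1-m)^2\omega$. By \eqref{nu}, this term is therefore $O(L/(\kappa^2r))=O(\kappa K^{-1/3})$.

For the first term, we use $G'(1)=0$, then \eqref{far} and Lemma \ref{l:kink} i):
$$
\int G'p_x=\int G''n(p+\kappa)=\int P''n(p+\kappa)+O(\kappa K^{-1/3}).
$$
We have $\int P''n=P'(1)-P'(0)=-1$ and $\int P''np=\frac12\int P'''n^2=3\av n$. Multiplying \eqref{third} by $\kappa$ and using \eqref{slow}, we obtain
\begin{equation}\label{id3}
3\kappa\av n-\kappa^2\approx0.
\end{equation}

\noindent{\bf Step 4:} A sum of squares.

We have $\av{p(1-2m)}=-\av n$ and $\av{(1-2m)^2}=\frac13$. Hence
$$
3\av{(p+\kappa(1-2m))^2}+\av{w^2}=\bigl(3\av{p^2}+\av{w^2}-\kappa^2\bigr)-2\bigl(3\kappa\av n-\kappa^2\bigr)\approx0,
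$$
by \eqref{id2} and \eqref{id3}. Both terms on the left are non-negative. The integral of $\av{w^2}$ over a step is thus $O(\kappa^2rK^{-1/3})$, which implies $\av{w^2}\approx0$. The other assertions follow from \eqref{id2} and \eqref{ode}.
\end{proof}

\subsection{Crossing the gap}

Define
$$
\bar r(z)=I_0^{1/d}(1-z^2)^{-\frac3{2d}},\qquad\mathfrak t(z)=\frac3{2d}\int_z^{z_0}\frac{\bar r(s)}{1-s^2}\,ds.
$$
These functions parametrize the solution of $F_1=F_2=0$ which starts from $z_0$ and has $I=I_0$.

\begin{prop}\label{prop:motion}
Assume \eqref{I0}. Assume that $\psi(0)$ does not vanish on $Z_{b_0}$, and that $\psi(0)^{b_0}$ has a kink with
$$
z_0\geq\tfrac12,\qquad b_0=(1-2\lambda)r_0,\qquad\kappa_0^3r_0^d=I_0.
$$
Set $K_0=\kappa_0^3r_0$, and
$$
\Xi=K_0^{-1/3}\log(2/\kappa_0)\ \text{ if }d=1,\qquad\Xi=K_0^{-1/3}\ \text{ if }d=2.
$$
If $\Xi$ is small enough, depending only on $\gamma$, then this kink extends to a track on an interval $[0,T]$ with $z(T)=-z_0$. Along this track, $K\gtrsim K_0$ and
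\begin{equation}\label{KY}
r(t)=(1+O(\Xi))\,\bar r(z(t)),\qquad t=\mathfrak t(z(t))+O(\Xi r_0).
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{l:spec}, the kink persists for $(t,b)$ near $(0,b_0)$, and $r$ is a smooth function of $(t,b)$. We let $b$ solve
$$
\dot b=\frac{10}\lambda\Bigl(1-2\lambda-\frac br\Bigr),
$$
and continue as long as the kink exists and
\begin{equation}\label{boot}
|\log(I/I_0)|<\lambda,\qquad\kappa>\kappa_0/2,\qquad z>-z_0.
\end{equation}
Under these conditions, $K\asymp K_0(\kappa/\kappa_0)^{3-3/d}\gtrsim K_0$. The ratio $b/r$ cannot reach an end of $[1-3\lambda,1-\lambda]$, because there $\dot b=\pm10$ points inwards while $|\dot r|\leq5$. So we do have a track.

Divide its time interval into steps with endpoints $t_0=0$, $t_{l+1}=t_l+r(t_l)/10$, the last step being possibly shorter. Let $\zeta={\rm artanh}\,z$, so that $\kappa=1/\cosh\zeta$. We compute
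$$
\dot\zeta=-\frac{2d}{3r}+\frac{F_1}{\kappa^2r},\qquad\frac d{dt}\log I=-\frac{3zF_1}{\kappa^2r}+\frac{dF_2}r.
$$
By \eqref{law} and \eqref{ibp}, $\zeta$ decreases by at least $1/30$ over each complete step, and never exceeds $\zeta_0+O(K_0^{-1/3})$. Hence $\kappa\geq\frac34\kappa_0$, and the numbers $\zeta_l=\zeta(t_l)$ form a $\frac1{30}$-separated subset of $[-\zeta_0,\zeta_0]$, where $\zeta_0\leq\log(2/\kappa_0)$. In the same way,
$$
|\log(I/I_0)|\lesssim\sum_lK(t_l)^{-1/3}\lesssim K_0^{-1/3}\sum_l\Bigl(\frac{\cosh\zeta_l}{\cosh\zeta_0}\Bigr)^{1-\frac1d}\lesssim\Xi.
$$
This is the first estimate in \eqref{KY}. For the second one, we have
$$
\frac d{dt}\mathfrak t(z)=\frac{\bar r(z)}r-\frac{3\bar r(z)}{2d\kappa^2r}F_1.
$$
Thus $\mathfrak t(z)-t$ varies by $O(\Xi r(t_l))$ over a step, and
$$
\sum_lr(t_l)\lesssim I_0^{1/d}\sum_l(\cosh\zeta_l)^{3/d}\lesssim r_0.
$$

In particular, the maximal time $T$ is finite. The functions $b$ and $z$ are Lipschitz, so they have limits at $T$, and $|z(T)|<1$. By Lemma \ref{l:track}, $\psi(T)$ does not vanish on $Z_{b(T)}$. The number $z(T)$ belongs to the spectrum of the limiting operator. It is therefore a simple isolated eigenvalue, and our eigenvalue lies on its branch for $t$ close to $T$. By Lemma \ref{l:kink} i), it is again a kink. The first two inequalities in \eqref{boot} hold with room to spare if $\Xi$ is small. Hence the construction could be continued beyond $T$ unless $z(T)=-z_0$.
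\end{proof}

\section{Proof of Theorems \ref{thm:un} and \ref{thm:deux}}

\subsection{The crossing forces a zero}\label{ss:zero}

\begin{prop}\label{prop:zero}
In the setting of Proposition \ref{prop:motion}, let $\delta>0$, and let $\Xi$ be small enough, depending on $\gamma$ and $\delta$. Then $\psi$ does not vanish on the boundary of some domain
$$
\mathcal D=\{t'\leq t\leq t'',\ b(t)\leq x\leq x_1\},
$$
and has degree $\pm1$ on it. For $t\in[t',t'']$,
\begin{equation}\label{loc}
|t-\mathfrak t(0)|\leq\delta r_0,\qquad|r(t)-I_0^{1/d}|\leq\delta I_0^{1/d}.
\end{equation}
Moreover, there is $\Lambda=\Lambda(\gamma)$ such that, at these times, the interval $|x-r(t)|\leq2\Lambda$ contains all the zeros of $\psi(t)$ in $\mathcal D$ and carries more than half of $\cE$.
\end{prop}

\begin{proof}
Let $\sigma\in(0,\frac18)$ be small. Let $t_+$ be the first time at which $z=-2\sigma$, and let $t_-$ be the last earlier time at which $z=2\sigma$. On $[t_-,t_+]$ we have $|z|\leq2\sigma$ and $\kappa\geq\frac12$. By \eqref{KY}, the bounds \eqref{loc} hold there if $\sigma$ and $\Xi$ are small.

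\smallskip\noindent{\bf Step 1:} No winding outside the core.

Fix $t\in[t_-,t_+]$, and let $x_\pm$ be given by Lemma \ref{l:kink} iii). The energy of $\psi^b$ outside $[x_-,x_+]$ is at most $\frac83(1-\gamma)+O(\Lambda^{-1/2})$. We claim that, if $\Lambda$ is large and $\sigma$ is small, depending on $\gamma$, then
\begin{equation}\label{avoid}
\xi(y)\notin[0,\infty)\ \text{ for }y\geq x_+,\qquad\xi(y)\notin(-\infty,0]\ \text{ for }y\leq x_-.
\end{equation}
Indeed, suppose that $\xi(y)=p\geq0$ at some $y\geq x_+$. Then $w(y)=-z$, and $\Pi(y)=-\Phi(p)+O(\sigma^2)$. By \eqref{sandwich} and \eqref{Phi} respectively,
$$
\int_y^\infty e(\psi^b)\geq\tfrac43+\Phi(p)-O(\sigma^2),\qquad\int_{x_+}^ye(\psi^b)\geq\tfrac43-\Phi(p)-O(\Lambda^{-1/2}).
$$
The sum is close to $\frac83$, which is a contradiction. The other case is symmetric.

Increasing $\Lambda$ if necessary, and then taking $\Xi$ small, we also get from Lemma \ref{l:kink} iii), \eqref{KY} and \eqref{I0} that
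$$
\int_{x_-}^{x_+}e(\psi)\,x^d\,dx>\tfrac83(1-\gamma)I_0\geq\tfrac12\cE.
$$
Together with \eqref{avoid}, this proves the last assertion of the proposition. The numbers $\Lambda$ and $\sigma$ are now fixed.

\smallskip\noindent{\bf Step 2:} Choice of two times.

By \eqref{slow}, $[t_-,t_+]$ begins with a step of length $\asymp\sigma r$ on which $z\geq\sigma$, and ends with one on which $z\leq-\sigma$. By Proposition \ref{prop:aver}, these two steps contain times $t'$ and $t''$ respectively at which $\av{w^2}\lesssim\sigma^{-1}K_0^{-1/3}$. On $|x-r|\leq2\Lambda$ we have $n\gtrsim e^{-6\Lambda}$, and $\|w_x\|_{L^2}\lesssim1$. If $\Xi$ is small, it follows that $|w|<\sigma$ on this interval at both times. Therefore
\begin{equation}\label{sign}
q>0\ \text{ on }[x_-,x_+]\text{ at time }t',\qquad q<0\ \text{ on }[x_-,x_+]\text{ at time }t''.
\end{equation}

\noindent{\bf Step 3:} The degree.

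By \eqref{avoid} and \eqref{sign}, $\xi$ does not vanish at times $t'$ and $t''$. Consider the continuous argument of $\xi$ which equals $\arcsin z$ at $x=-\infty$. By \eqref{avoid}, it stays in $(-\pi,\pi)$ up to $x_-$. At time $t'$, it then stays in $(0,\pi)$ up to $x_+$, and in $(0,2\pi)$ afterwards. By \eqref{lim}, its limit at $+\infty$ is $\pi-\arcsin z$. At time $t''$, the same reasoning gives the limit $-\pi-\arcsin z$.

Since \eqref{lim} is uniform on $[t',t'']$, the function $\xi$ has degree $\pm1$ on the boundary of the rectangle $\{t'\leq t\leq t'',\ |x|\leq x_1\}$ when $x_1$ is large. So does $\psi^b=\xi e^{i\theta}$, because $\theta$ is continuous in the whole rectangle. Finally, $\psi^b$ does not vanish for $x\leq b(t)$, and it coincides with $\psi$ for $x\geq b(t)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:deux}}

The profile $\psi(0)=\rho e^{i\varphi}$ of \eqref{pulse} is a function of $y=\eps(x-R/\sqrt2)$, and thus extends to an admissible function on $\R$. We look for a kink of the form
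$$
z_0=\cos(\eps h),\qquad\theta=\varphi-\tfrac\pi2+\eps\alpha(y).
$$
Then $\xi=\rho\,(\sin\eps\alpha+i\cos\eps\alpha)$, and \eqref{ric} becomes
\begin{equation}\label{alpha}
\alpha'=-U+\frac2{\eps^2}\Bigl(\sqrt{1+\eps^2A}\,\cos\eps\alpha-\cos\eps h\Bigr).
\end{equation}
Let $[-y_0,y_0]$ contain the supports of $A$ and $U$. Outside this interval the constants $\pm h$ solve \eqref{alpha}, so that \eqref{lim} holds if $\alpha(\mp y_0)=\pm h$.

We solve \eqref{alpha} with $\alpha(-y_0)=h$. The equation extends smoothly to $\eps=0$, where it reads $\alpha'+\alpha^2=h^2+A-U$. For $(\eps,h)=(0,k)$, the solution is the logarithmic derivative of the positive ground state of $-\partial_y^2+A-U$, and it satisfies $\alpha(y_0)+h=0$. The function $Y=\partial_h\alpha$ solves $Y'=2k-2\alpha Y$ with $Y(-y_0)=1$, and is therefore positive. The implicit function theorem provides $h=k+O(\eps)$ such that $\alpha(y_0)+h=0$, with $\alpha$ bounded uniformly in $\eps$. Then $w=O(\eps^2)$, and we have a kink.

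As $\eps\to0$, uniformly for $R\geq\eps^{-3}$,
$$
\kappa_0=(1+o(1))k\eps,\qquad r_0=\frac R{\sqrt2}+O(\eps^{-1}),\qquad\cE=(1+o(1))\,\eps^3r_0^d\int(A^2+U^2).
$$
By \eqref{crit}, condition \eqref{I0} holds with $I_0=\kappa_0^3r_0^d$ and some $\gamma$ depending only on $A$ and $U$. Truncation at $b_0=(1-2\lambda)r_0$ leaves $\psi(0)$ unchanged. Since $K_0$ is comparable to $\eps^3R$, the assumption on $R$ makes $\Xi$ as small as we wish when $C$ is large.

Proposition \ref{prop:zero}, applied with $\delta/10$, now provides a zero of $\psi$ in $\mathcal D$, together with the concentration of the energy. To locate this zero, set $r_*=I_0^{1/d}=\kappa_0^{3/d}r_0$. Taking $\bar r$ as the variable of integration,
$$
\mathfrak t(0)=\frac12\int_{r_*}^{r_0}\bigl(1-(r_*/\bar r)^{2d/3}\bigr)^{-1/2}d\bar r=(1+o(1))\frac{r_0}2.
$$
Moreover $r_*\geq K_0$, so that $\Lambda/r_*$ is small. Since $\tau=2t$ and $|X|=\sqrt2x$, the estimates on $\tau_*$ and $R_*$ follow from \eqref{loc}.

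Finally, if a datum is close enough to $\Psi^0$ in $H^2$, its solution is uniformly close to $\Psi$ for $0\leq\tau\leq2t''$. Its restriction to any half-line issuing from the origin then has degree $\pm1$ on $\partial\mathcal D$, and so it vanishes in $\mathcal D$.\qed

\subsection{Proof of Theorem \ref{thm:un}}

Fix $A$ and $U$ satisfying \eqref{crit}. Apply Theorem \ref{thm:deux} with $\delta=\frac12$ and $R=C\eps^{-3}|\log\eps|^3$. By \eqref{scale},
$$
(a^0_\eps,u^0_\eps)(X)=\sqrt2\,\eps\Bigl(A(y),\,U(y)\frac X{|X|}\Bigr),\qquad y=\frac{|X|-\eps R}{\sqrt2}.
$$
Therefore $M\leq C(s)\,\eps\sqrt{\eps R}\leq C(s)|\log\eps|^{3/2}$. The map $\Psi^0\mapsto(a^0_\eps,u^0_\eps)\in H^{s+1}\times H^s$ is continuous on the non-vanishing elements of $1+H^{s+1}$. We may thus take for $\mathcal O_\eps$ a small neighbourhood of $\Psi^0$.

Choose distinct points $X_1,\dots,X_{2\ell}$ on the circle $|X|=R_*$. At these points $\Psi(\tau_*)$ vanishes, and its differential, seen as a real $2\times2$ matrix, is singular. A singular matrix is a limit of matrices with determinant of either sign. Add to $\Psi(\tau_*)$ a small linear function of $X-X_j$, cut off near $X_j$, for each $j$. We obtain a function, arbitrarily close to $\Psi(\tau_*)$ in $H^{s+1}$, for which each $X_j$ is a non-degenerate zero of prescribed degree $\pm1$. Such zeros persist under small $\mathcal C^1$ perturbations. The conclusion follows, since the flow at time $\tau_*$ is a homeomorphism of $1+H^{s+1}$.\qed

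\section{Proof of Theorem \ref{thm:trois}}

By approximation, we may assume that the solution is smooth. In this section we work in the variables of $(a,u)=(a_\eps,u_\eps)$, and $t=\eps\tau$. Let $g=\nabla\log(1+\eps a/\sqrt2)$ and $Y=(a,u,g)$, so that $\|Y(0)\|_{H^s}\lesssim M$. The energy estimate of \cite[Section 3.2]{BDS} states that, as long as $\frac12\leq\rho\leq2$,
\begin{equation}\label{energy}
\|Y(t)\|_{H^s}\lesssim\|Y(0)\|_{H^s}+\eps\int_0^t\|\nabla Y\|_{L^\infty}\|Y\|_{H^s}.
\end{equation}
The hydrodynamical form of $(GP)$ may be written
\begin{align*}
\partial_ta+\sqrt2\,\div u&=-\eps\,\div(au),\\
\partial_tu+\sqrt2\,\nabla\Gamma^2a&=\eps\nabla\Bigl(\frac{|g|^2-|u|^2}2-\frac\eps{\sqrt2}\div(ag)\Bigr),
\end{align*}
where $\Gamma=(1-\frac{\eps^2}2\Delta)^{1/2}$. Let $\Omega(k)=k\sqrt{2+\eps^2k^2}$. The radial function $W=\Gamma a+i|D|^{-1}\div u$ satisfies, by the tame product estimate,
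\begin{equation}\label{W}
\|\partial_tW-i\Omega(|D|)W\|_{H^{s-2}}\lesssim\eps\|Y\|_{L^\infty}\|Y\|_{H^s}.
\end{equation}
We use the following estimate, which is proved in Appendix \ref{a:disp}.

\begin{lem}\label{l:disp}
If $\hat f(\eta)=F(|\eta|)e^{il\arg\eta}$ on $\R^2$, with $|l|\leq2$, then, uniformly in $\eps$ and $T$,
$$
\|e^{it\Omega(|D|)}f\|_{L^2([0,T];L^\infty)}\lesssim\sqrt{\log(2+T)}\,\|f\|_{H^2}.
$$
\end{lem}

We have $a=\Gamma^{-1}\Re W$ and $u=-\nabla|D|^{-1}\Im W$. The derivatives of $a$ of order at most two, and of $u$ of order at most one, are thus obtained from $W$ by multipliers of order at most two whose angular parts are trigonometric polynomials of degree at most two. These derivatives control $\|Y\|_{W^{1,\infty}}$ as long as $\eps\|Y\|_{H^s}$ is small, a condition which also ensures $\frac12\leq\rho\leq2$. Set
$$
\mathcal N(T)=\|Y\|_{L^\infty_T(H^s)}+(\log(2+T))^{-1/2}\|Y\|_{L^2_T(W^{1,\infty})}.
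$$
Since $s-2\geq4$, Lemma \ref{l:disp}, Duhamel's formula, \eqref{energy} and \eqref{W} give
$$
\mathcal N(T)\lesssim M+\eps\sqrt{T\log(2+T)}\;\mathcal N(T)^2
$$
as long as $\eps\mathcal N(T)$ is small. By continuity, $\mathcal N(T)\lesssim M$ whenever $T\log(2+T)\leq c(\eps M)^{-2}$, and $\Psi$ has no zero for $\tau\leq T/\eps$. This proves the theorem.\qed

\appendix

\section{Truncation estimates}\label{a:trunc}

We prove Lemma \ref{l:trunc}. We write $\chi_j$ for $\chi_j(x/b(t))$, and set $E=1+e(\psi)\mathbf 1_{Z_b}$. By Lemma \ref{l:track} and its proof, $\rho\asymp1$ on $Z_b$ and $\int_{Z_b}e(\psi)\lesssim1$. On $Z_b$, equation \eqref{rad} gives
$$
\rho_t=-\rho\varphi_{xx}+O(E),\qquad\varphi_t=\frac{\rho_{xx}}\rho+O(E)=(\log\rho)_{xx}+O(E).
$$
Differentiating $\varphi^b=\varphi+\int_x^b(1-\chi_1)\varphi_x$ in time, we find
$$
\partial_t\varphi^b=\chi_1\varphi_t+\int_x^b(\partial_x\chi_1\,\varphi_t-\partial_t\chi_1\,\varphi_x)=\chi_1\varphi_t+O(E).
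$$
Here we integrated $(\log\rho)_{xx}$ by parts, and used that the derivatives of $\chi_1$ are $O(1/b)$. Similarly, $\partial_t\rho^b=\chi_2\rho_t+O(1)$. Since $\chi_1\rho^b=\chi_1\rho$, it follows that, for $x\leq b$,
$$
\cH^1=(\chi_1-\chi_2)\,e^{i(\varphi^b-\theta)}(\rho\varphi_{xx}+i\rho_{xx})+O(E).
$$
As $|\theta_x|\leq2$, we may write
$$
\cH^1=H_0+\partial_xH_1,\qquad H_1=(\chi_1-\chi_2)\,e^{i(\varphi^b-\theta)}(\rho\varphi_x+i\rho_x),
$$
where $H_0$ and $H_1$ vanish for $x>b$ and are $O(E)$. In particular, their $L^1$ norms on unit intervals are bounded.

By Lemma \ref{l:kink} and an integration by parts,
$$
\Bigl|\int_{-\infty}^xn\cH^1-n(x)H_1(x)\Bigr|\lesssim\kappa^{-1}n(\min(x,b)).
$$
Hence $|\dot z^1|\lesssim e^{-\kappa(r-b)}$. Let $g(x)=e^{-\kappa(\min(x,r)-b)_+}$. We integrate the first equation in \eqref{lin} from $-\infty$ if $x\leq r$, and from $+\infty$ otherwise, and then the second one from $r$. This gives
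$$
|\vartheta^1|\lesssim|H_1|+\kappa^{-1}g,\qquad|\mu^1-\mu^1(r)|\lesssim|H_1|+\kappa^{-1}(1+|x-r|)g.
$$
Now $e^{-\kappa(r-x)_+}g(x)=e^{-\kappa(r-b)}e^{-\kappa(b-x)_+}$, and $\kappa\geq r^{-1/3}$. The integrals of both right-hand sides against $\varpi$ are therefore $O(r^Ce^{-\kappa(r-b)})$, for an absolute constant $C$. The same bound holds for $\mu^1(r)$, since $\av{\mu^1}=0$ and $n\lesssim\varpi$. The lemma follows from $\kappa(r-b)\geq\lambda r^{2/3}$.\qed

\section{Dispersive estimates}\label{a:disp}

We prove Lemma \ref{l:disp}. At distance $\varrho$ from the origin, the modulus of $e^{it\Omega(|D|)}f$ is a constant multiple of that of
$$
h(t,\varrho)=\int_0^\infty e^{it\Omega(k)}J_l(k\varrho)F(k)\,k\,dk.
$$
The Bessel function $J_l$ satisfies $|J_l(y)|+|J_l'(y)|\lesssim(1+y)^{-1/2}$, and $\Omega'\geq\sqrt2$. Plancherel's theorem in time gives
$$
\int_\R\bigl(|h|^2+|\partial_\varrho h|^2\bigr)dt\lesssim\int_0^\infty\frac{k(1+k^2)}{1+k\varrho}|F|^2\,k\,dk\lesssim\frac{\|f\|_{H^2}^2}{1+\varrho}.
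$$
By the one-dimensional Sobolev inequality on $[0,1+T]$,
$$
\int_0^T\sup_{\varrho\leq1+T}|h|^2\,dt\lesssim\log(2+T)\,\|f\|_{H^2}^2.
$$
For $\varrho\geq1+T$, we have $|h|^2\leq2\int_\varrho^\infty|h||\partial_\varrho h|\lesssim(1+T)^{-1}\|f\|_{H^1}^2$. Integrating this bound over $[0,T]$ completes the proof.\qed

\end{document}
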